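# The Sachdev–Ye–Kitaev model is maximally chaotic

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove Kitaev's prediction that the SYK model is maximally chaotic. For every even interaction order $q\ge4$ and every positive temperature, the regularized squared anticommutator converges, as $N\to\infty$, to the solution of the ladder equation. This solution grows like $Ce^{\lambda t}$ with $\lambda>0$, and $\beta\lambda\to2\pi$ at low temperature. We also prove that the solution of the Schwinger–Dyson equation approaches the conformal solution, with an explicit rate. The large-$N$ limit rests on a summability bound for anticommutators, analogous to one in the tree-decay method for fermionic multi-commutators of Bru, de Siqueira Pedra and Hertling.

## 1. Introduction

Fix an even $q\ge4$, put $\Delta=1/q$, and let $\beta,J>0$. For even $N$, let $\psi_1,\dots,\psi_N$ be Hermitian matrices with $\{\psi_i,\psi_j\}=2\delta_{ij}$. The SYK Hamiltonian is
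$$H=\sigma\sum_{|I|=q}\xi_I\Gamma_I,\qquad \Gamma_I=\mathrm i^{q/2}\psi_{i_1}\cdots\psi_{i_q},\qquad \sigma^2=\frac{J^2(q-1)!}{4N^{q-1}},$$
where $I=\{i_1<\dots<i_q\}$ and the $\xi_I$ are independent standard Gaussians. Our $J$ is $2^{1-q/2}$ times the coupling of [MS].

Write $A(t)=e^{\mathrm iHt}Ae^{-\mathrm iHt}$ and $\varrho=e^{-\beta H}/\operatorname{Tr}e^{-\beta H}$. The standard measure of many-body chaos is the out-of-time-order correlator
$$F_N(t_1,t_2)=\sum_{j=1}^N\operatorname{Tr}\big(\varrho^{1/2}X_{1j}(t_1)\varrho^{1/2}X_{1j}(t_2)\big),\qquad X_{ij}(t)=\tfrac12\{\psi_i(t),\psi_j\}.$$

Kitaev [K] and Maldacena and Stanford [MS] predicted that $F_N(t,t)$ grows exponentially at large $N$, with a rate asymptotic to the value $2\pi/\beta$ of the chaos bound [MSS]. This prediction is a main reason for regarding SYK as a model of a black hole. Its derivation sums ladder diagrams formally and then replaces the propagator by the conformal ansatz of [SY, PG].

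### Previous rigorous results

- Lucas [L] proved an *upper* bound on the growth rate at *infinite* temperature, for Rademacher couplings. See also [CL].
- The limiting free energy was found at high temperature in [GPSZ] and at all temperatures by He [H]. The latter paper also proves existence and uniqueness for the Schwinger–Dyson equation (1.2) below.
- For $q=4$, Schmidhuber and Zlokapa [SZ] proved quantitative concentration around the imaginary-time saddle point at all temperatures. They list out-of-time-order correlators among the directions for future work.
- Gurau [G] studied the sense in which the conformal ansatz solves the truncated, low-frequency equation.

To my knowledge, none of the following was proved before: convergence of $F_N$, an exponential lower bound on its limit, the conformal limit of the full equation (1.2), or maximal chaos.

### Results

A *Lehmann function* is a function on the strip $0\le\operatorname{Re}z\le\beta$ of the form
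$$f(\beta/2+y)=\int e^{xy}\,m_f(dx),$$
where $m_f\neq0$ is an even positive measure and $\rho_f(dx)=\cosh(\beta x/2)\,m_f(dx)$ is finite. Then $\rho_f(\mathbb R)=f(0)$. Products of Lehmann functions are Lehmann functions, with $m_{f_1f_2}=m_{f_1}*m_{f_2}$. For $\operatorname{Re}z>0$ and $\omega_n=(2n+1)\pi/\beta$, $n\ge0$, set
$$R_f(z)=\int_0^\infty e^{-zt}\operatorname{Re}f(\mathrm it)\,dt=\int\frac{\rho_f(dx)}{z-\mathrm ix},\qquad \hat f_n=\frac12\int_0^\beta f(\tau)\sin(\omega_n\tau)\,d\tau. \tag{1.1}$$
Direct integration gives $\hat f_n=R_f(\omega_n)=\int\omega_n(\omega_n^2+x^2)^{-1}\rho_f(dx)$.

Let $G$ be the unique Lehmann function with $G(0)=1$ that solves the Schwinger–Dyson equation
$$1/\hat G_n=\omega_n+\hat\Sigma_n,\qquad \Sigma=J^2G^{q-1}. \tag{1.2}$$
Existence and uniqueness are reproved in Section 3. Define
$$G_R(t)=\operatorname{Re}G(\mathrm it),\qquad W(t)=G(\beta/2+\mathrm it),\qquad V(t)=(q-1)J^2W(t)^{q-2}\ge0.$$
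The ladder equation is
$$F(t_1,t_2)=G_R(t_1)G_R(t_2)+\int_0^{t_1}\!\!\int_0^{t_2}G_R(t_1-s_1)G_R(t_2-s_2)V(s_1-s_2)F(s_1,s_2)\,ds_2\,ds_1. \tag{1.3}$$
Iteration shows that it has a unique continuous solution on $[0,\infty)^2$, and that $|F|\le e^{C(t_1+t_2)}$.

**Theorem 1 (large-$N$ limit).** For all $\beta,J>0$ and $t_1,t_2\ge0$, $F_N(t_1,t_2)\to F(t_1,t_2)$ in probability.

**Theorem 2 (chaos at every temperature).** For all $\beta,J>0$ there are $C_*>0$, $\lambda=\lambda(\beta,J)>0$ and $\lambda'<\lambda$ such that
$$F(t,t)=C_*e^{\lambda t}+O(e^{\lambda't})\qquad(t\to\infty).$$

**Theorem 3 (conformal limit).** Let
$$G_c(\tau)=b\Big(\frac{\pi}{\beta J\sin(\pi\tau/\beta)}\Big)^{2\Delta},\qquad b=\Big(\frac2\pi(1-2\Delta)\tan\pi\Delta\Big)^{1/q}.$$
For all $\beta,J>0$,
$$\frac\pi\beta\int_0^\beta\Big(\frac{G(\tau)}{G_c(\tau)}-1\Big)^2\frac{d\tau}{\sin^{1-2\Delta}(\pi\tau/\beta)}\le b^{1-q}\Big(\frac\pi{\beta J}\Big)^{2\Delta}.$$

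**Theorem 4 (maximal chaos).** For every even $q\ge4$,
$$\lim_{\beta J\to\infty}\beta\,\lambda(\beta,J)=2\pi.$$

The limits are taken in the usual order: $N\to\infty$, then $t\to\infty$, then $\beta J\to\infty$. We do not treat times that grow with $N$, and we do not prove the inequality $\lambda\le2\pi/\beta$ at finite $\beta J$.

### Method

Bru, de Siqueira Pedra and Hertling [BPH, Section 4], building on [FMU], expand multi-commutators of fermionic monomials along trees. Each edge carries an anticommutator, and the remaining monomial has norm at most one. Summability of the anticommutators then gives bounds that are uniform in the volume and in the state.

For their free fermions the anticommutators are scalars that decay in space. In SYK they are operators, and there is no space. Lemma 5, proved by Gaussian integration by parts and Gronwall's inequality, provides an analogous summability: the anticommutators can be summed against an *arbitrary family of thermal vectors*. This estimate controls the error terms in Theorem 1. Theorems 2–4 are then proved by analysing (1.2) and (1.3).

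## 2. Summability of anticommutators

Constants $C$ do not depend on $N$ or on fermion indices. They may depend on $q,\beta,J$, on bounds for the times involved, and on the number of factors in a product. We write $\operatorname{Av}_l=N^{-1}\sum_l$ and $\partial_I=\partial/\partial\xi_I$. The matrix-valued functions of $\xi$ that we differentiate are smooth, with derivatives of at most exponential growth, so Gaussian integration by parts applies.

Let $\mathcal H$ be the Hilbert space of random matrices with norm $\|v\|^2=\mathbb E\operatorname{Tr}v^*v$. Put $Z=\mathbb E\operatorname{Tr}e^{-\beta H}$ and $\Omega=Z^{-1/2}e^{-\beta H/2}$. A *word* is an element
$$v=Z^{-1/2}u_0e^{-z_1H}u_1\cdots e^{-z_pH}u_p,\qquad \operatorname{Re}z_r\ge0,\quad\sum_r\operatorname{Re}z_r=\beta/2,$$
where the $u_r$ are deterministic matrices of operator norm at most one. Its *length* is $\sum_r|z_r|$. The adjoint of a word is a word, and Hölder's inequality for Schatten norms gives $\|v\|\le1$.

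For deterministic $A$, Duhamel's formula gives
$$\partial_Ie^{-zH}=-\sigma z\int_0^1e^{-\theta zH}\Gamma_Ie^{-(1-\theta)zH}d\theta,\qquad\partial_IA(t)=\mathrm i\sigma\int_0^t[\Gamma_I(s),A(t)]\,ds. \tag{2.1}$$
So if $v$ has length at most $L$, then $\partial_Iv$ is $\sigma L$ times an average of words of the same length as $v$.

For $i\in I$ write $\Gamma_I=\mathrm i\psi_i\eta_I$, suppressing the dependence of $\eta_I$ on $i$. Then $\eta_I$ is Hermitian and equals a phase times the product of the other $q-1$ fermions. Moreover,
$$\mathrm i[H,\psi_i]=2\sigma\sum_{I\ni i}\xi_I\eta_I. \tag{2.2}$$
The sum has $n_N=\binom{N-1}{q-1}$ terms, where $4\sigma^2n_N\le J^2$ and $4\sigma^2n_N\to J^2$.

Two integrations by parts give the standard identity
$$\Big\|\sum_I(\xi_Iw_I-\partial_Iw_I)\Big\|^2=\sum_I\|w_I\|^2+\sum_{I,K}\langle\partial_Kw_I,\partial_Iw_K\rangle.$$
It implies
$$2\sigma\Big\|\sum_{I\ni i}\xi_Iw_I\Big\|\le J\max_I\|w_I\|+\frac{J^2}\sigma\max_{I,K}\|\partial_Kw_I\|. \tag{2.3}$$
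In particular, inserting $[H,\psi_i]$ anywhere in a word of length $L$ gives an element of norm at most $J+J^2L$.

Finally, for any matrix $B$ we have the expansion that underlies [BPH]:
$$\psi_{i_1}\cdots\psi_{i_p}B-(-1)^pB\psi_{i_1}\cdots\psi_{i_p}=\sum_{r=1}^p(-1)^{p-r}\psi_{i_1}\cdots\psi_{i_{r-1}}\{\psi_{i_r},B\}\psi_{i_{r+1}}\cdots\psi_{i_p}. \tag{2.4}$$

**Lemma 5.** For each $L$ there is $C$ such that, for all $N$, all $i$, all $|t|,|t'|\le L$, and all words $v_1,\dots,v_N$ of length at most $L$,
$$\Big\|\sum_k\{\psi_i(t),\psi_k(t')\}v_k\Big\|\le C, \tag{2.5}$$
$$\sum_k\big\|\{\psi_i(t),\psi_k(t')\}v_k\big\|^2\le C. \tag{2.6}$$
The same bounds hold with $v_k$ on the left.

*Proof.* For $0\le t\le L$, let $a(t)$ be the supremum of $\|\sum_k\{\psi_i,\psi_k(-s)\}v_k\|$ over $0\le s\le t$, over $i$, and over all families of words of length at most $L-s$. This function is nondecreasing and at most $2N$.

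Take words $v_k$ of length at most $L-t$. By (2.2),
$$\sum_k\{\psi_i,\psi_k(-t)\}v_k=2v_i+\int_0^te^{-\mathrm iH(t-s)}\,2\sigma\sum_{I\ni i}\xi_Iw_I(s)\,ds,$$
where
$$w_I(s)=\sum_k\{\eta_I,\psi_k(-s)\}v_k',\qquad v_k'=e^{\mathrm iH(t-s)}v_k.$$
The words $v'_k$ have length at most $L-s$. Expand $w_I(s)$ by (2.4). The monomials on the left are unitaries independent of $k$, and those on the right can be absorbed into the words. Hence $\|w_I(s)\|\le q\,a(s)$.

The same argument bounds the part of $\partial_Kw_I$ in which $v_k'$ is differentiated by $q\sigma L\,a(s)$. For the other part, (2.1) gives
$$\partial_K\psi_k(-s)=-\mathrm i\sigma\int_0^se^{-\mathrm iH(s-u)}[\Gamma_K,\psi_k(-u)]e^{\mathrm iH(s-u)}\,du.$$
The anticommutator with $\eta_I$ has two terms. In each of them, $[\Gamma_K,\psi_k(-u)]$ has a $k$-independent unitary on its left and a word of length at most $L-u$ on its right. By (2.4), this part has norm at most $2q\sigma L\,a(s)$.

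Now (2.3) yields
$$a(t)\le2+(qJ+3qJ^2L)\int_0^ta(s)\,ds.$$
Gronwall's inequality bounds $a$ uniformly in $N$. The other direction of time is identical.

Conjugating by $e^{\mathrm iHt}$ and enlarging $L$ gives (2.5). To get (2.6), multiply the $v_k$ by independent random signs and average the square of (2.5). Taking adjoints gives the last statement. ∎

We will use the following **exchange rule**. Insert $\{\psi_i(t),\psi_l(t')\}$ anywhere in an expression $\mathbb E\operatorname{Tr}(vv')$, where $v,v'$ are words of bounded length that may depend on $l$. Cut the trace at the insertion and again at imaginary-time distance $\beta/2$ from it. By (2.6) and Cauchy–Schwarz, the average over $l$ is $O(N^{-1/2})$. So in such a trace, adjacent fermions with independently averaged indices can be anticommuted at cost $O(N^{-1/2})$.

## 3. Factorization in real time

Related imaginary-time factorization results appear in [H, SZ]. We need a statement in $\mathcal H$ and derive it from Lemma 5. As in [H], equation (1.2) arises from Gaussian integration by parts.

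**Proposition 6.** Equation (1.2) has a unique Lehmann solution with $G(0)=1$. For all real $t,t'$,
$$\big\|\operatorname{Av}_l\psi_l(t)\psi_l(t')\Omega-G(\mathrm i(t-t'))\Omega\big\|\to0, \tag{3.1}$$
$$\big\|\operatorname{Av}_l\psi_l(t)\Omega\psi_l(t')-W(t-t')\Omega\big\|\to0. \tag{3.2}$$

We use two standard facts.

**(A)** Let $f_N$ be uniformly bounded analytic functions on a strip, continuous on its closure, with scalar or Hilbert-space values. If $f_N\to0$ pointwise on one edge, then $f_N\to0$ in the open strip. This follows from subharmonicity of $\log\|f_N\|$.

**(B)** An analytic function of polynomial growth on a right half-plane that vanishes at all large $\omega_n$ is zero. This follows from the Blaschke condition.

*Proof of Proposition 6.*

**Step 1: uniqueness.** For two solutions $G_1,G_2$, Parseval's identity gives
$$0\le\int_0^\beta(G_1-G_2)(\Sigma_1-\Sigma_2)\,d\tau=-\frac8\beta\sum_n\frac{(\hat G_{1,n}-\hat G_{2,n})^2}{\hat G_{1,n}\hat G_{2,n}}.$$
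Hence $G_1=G_2$.

**Step 2: a commutative limit.** Put $\langle A\rangle=\mathbb E\operatorname{Tr}(\Omega A\Omega)$ and $M(t,t')=\operatorname{Av}_l\psi_l(t)\psi_l(t')$. The $M(t,t')$ are contractions with $M(t,t')^*=M(t',t)$. By (2.3), their joint moments are locally Lipschitz in the times, uniformly in $N$. From any subsequence we can therefore extract one along which all joint moments converge.

By the exchange rule, the limiting state vanishes on the ideal generated by commutators. The GNS construction and the Gelfand–Naimark theorem then give random variables $\mathsf M(t,t')$, bounded by one, with these moments. We write $\mathsf E$ for their expectation. For a polynomial $P$ in the $M$'s, let $\mathsf P$ be the same polynomial in the $\mathsf M$'s. Such polynomials are dense in $L^2(\mathsf E)$.

The function $s\mapsto\langle PM(t+s,t'+s)\rangle$ is analytic and uniformly bounded on $0\le\operatorname{Im}s\le\beta$. Its value at $s+\mathrm i\beta$ is $\langle M(t+s,t'+s)P\rangle$. The two boundary values have the same continuous limit. By the Poisson formula, the limit extends to a bounded, $\mathrm i\beta$-periodic entire function, so it is constant. Thus $\mathsf M(t,t')=\mathsf M(t-t',0)$ almost surely.

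By (2.3), $t\mapsto\mathsf M(t,0)$ is locally Lipschitz in $L^2$, so it has a continuous version. It is almost surely positive definite, because $\sum_{a,b}\bar c_ac_bM(t_a,t_b)\ge0$. Bochner's theorem gives a random probability measure $\mu$ with $\mathsf M(t,0)=\int e^{-\mathrm itx}\mu(dx)$.

Next consider $s\mapsto\operatorname{Av}_l\langle P\psi_l\psi_l(s)\rangle$ on the same strip. Its value at $s+\mathrm i\beta$ is $\operatorname{Av}_l\langle\psi_l(s)P\psi_l\rangle$. By the exchange rule, the limits on the lower and upper edges are
$$\mathsf E\Big[\mathsf P\int e^{\mathrm isx}\mu(dx)\Big]\qquad\text{and}\qquad\mathsf E\Big[\mathsf P\int e^{-\mathrm isx}\mu(dx)\Big].$$
Integrate against a function with Fourier transform in $C_c^\infty$ and shift the contour. This gives $\mu(-dx)=e^{-\beta x}\mu(dx)$ almost surely. Hence $\mathsf G(z)=\int e^{-zx}\mu(dx)$ is a random Lehmann function, with $\mathsf G(0)=1$ and $\mathsf M(t,t')=\mathsf G(\mathrm i(t-t'))$.

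**Step 3: $\mathsf G$ solves (1.2).** For $0\le\tau<\beta$ let
$$y_N(\tau)=Z^{-1}\operatorname{Av}_i\mathbb E\operatorname{Tr}\big(e^{-(\beta-\tau)H}\psi_ie^{-\tau H}\psi_iP\big).$$
By (A), $y_N(\tau)\to\mathsf E[\mathsf P\,\mathsf G(\tau)]$. Compute $y_N'$ from (2.2) and integrate by parts in $\xi_I$. Terms in which $P$ is differentiated are $O(N^{-1/2})$, by (2.1), (2.4) and the exchange rule. Thus
$$y_N'(\tau)=2\mathrm i\sigma^2n_N\int_0^\beta S_N(\tau,u)\,du+O(N^{-1/2}).$$
Here $S_N$ is the average over $i$ and $I\ni i$ of
$$Z^{-1}\mathbb E\operatorname{Tr}\big(e^{-(\beta-u)H}\Gamma_Ie^{-(u-\tau)H}\eta_Ie^{-\tau H}\psi_iP\big)\quad\text{if }u>\tau,$$
$$Z^{-1}\mathbb E\operatorname{Tr}\big(e^{-(\beta-\tau)H}\eta_Ie^{-(\tau-u)H}\Gamma_Ie^{-uH}\psi_iP\big)\quad\text{if }u<\tau.$$

Each expression contains two copies of $\eta_I$. Since $\eta_I=\eta_I^*$, we may write them as
$$\psi_{k_1}\cdots\psi_{k_{q-1}}\qquad\text{and}\qquad\psi_{k_{q-1}}\cdots\psi_{k_1}, \tag{3.3}$$
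because the phases cancel. At cost $O(1/N)$ we may average over independent indices $i,k_1,\dots,k_{q-1}$.

For purely imaginary $u$ and $\tau$, the exchange rule shows that the two expressions converge to
$$\mathrm i\,\mathsf E\big[\mathsf P\,\mathsf G(u-\tau)^{q-1}\mathsf G(u)\big]\qquad\text{and}\qquad-\mathrm i\,\mathsf E\big[\mathsf P\,\mathsf G(\tau-u)^{q-1}\mathsf G(u)\big].$$
Applying (A) successively to the two time increments extends these limits to the stated real ranges. We integrate in $\tau$, use bounded convergence, and then use that $P$ is arbitrary. Almost surely,
$$\mathsf G'(\tau)=\frac{J^2}2\Big(\int_0^\tau\mathsf G(\tau-u)^{q-1}\mathsf G(u)\,du-\int_\tau^\beta\mathsf G(u-\tau)^{q-1}\mathsf G(u)\,du\Big).$$
The bracket is an antiperiodic convolution. Integrating against $e^{\mathrm i\omega_n\tau}$ gives
$$-2+2\omega_n\hat{\mathsf G}_n=-2J^2(\mathsf G^{q-1})^\wedge_n\,\hat{\mathsf G}_n,$$
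which is (1.2).

By Step 1, $\mathsf G=G$ is deterministic and independent of the subsequence. Convergence of the first two moments of $M$ now gives (3.1).

**Step 4: proof of (3.2).** On $0\le\operatorname{Re}z\le\beta/2$ consider
$$Z^{-1/2}\operatorname{Av}_l\psi_le^{-zH}\psi_le^{-(\beta/2-z)H}-G(z)\Omega.$$
By (3.1) it tends to zero on $\operatorname{Re}z=0$, and by (A) it tends to zero in the open strip. By (2.3) these functions are locally equicontinuous on the closed strip, so they also tend to zero on $\operatorname{Re}z=\beta/2$. Take $z=\beta/2+\mathrm i(t-t')$ and conjugate by $e^{\mathrm iHt}$. ∎

Put $\Sigma_R(t)=\operatorname{Re}\Sigma(\mathrm it)$. By (B) and Laplace inversion, (1.2) implies
$$\frac1{R_G(z)}=z+R_\Sigma(z)\quad(\operatorname{Re}z>0),\qquad G_R'(t)=-\int_0^t\Sigma_R(t-s)G_R(s)\,ds. \tag{3.4}$$

## 4. Proof of Theorem 1

For odd operators $A,B$ define
$$\mathcal B(A,B)=\tfrac14\sum_j\mathbb E\operatorname{Tr}\big(\Omega\{A,\psi_j\}\Omega\{B,\psi_j\}\big).$$
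Let $\bar F_N(t_1,t_2)=\mathcal B(\psi_i(t_1),\psi_i(t_2))$. By permutation symmetry this does not depend on $i$. By (2.6) it is locally bounded, uniformly in $N$.

### 4.1 Contraction rules

Let $A,B$ be odd products of fermions at real times, such that each index variable occurs exactly twice in $AB$. Expanding the anticommutators with $\psi_j$ as in (2.4) writes $\mathcal B(A,B)$ as a signed sum of terms
$$T=\sum_j\mathbb E\operatorname{Tr}(\Omega A'\Omega B')=\sum_j\mathbb E\operatorname{Tr}\big(X_{kj}(s)\,v\,X_{k'j}(s')\,v'\big).$$
Here $A'$ is $A$ with one factor $\psi_k(s)$ replaced by $X_{kj}(s)$, and $B'$ is obtained from $B$ in the same way. The factors $v,v'$ are words.

By (2.6), $T=O(1)$ for all values of the indices. An average over distinct indices can therefore be replaced by an average over independent indices, at cost $O(1/N)$.

**Rule 1.** *If $k$ and $k'$ are different index variables, then $\operatorname{Av}_kT=O(N^{-1/2})$.*

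The second occurrence of $k$ lies in just one of $v,v'$. If it lies in $v=v_k$, Lemma 5 gives
$$|\operatorname{Av}_kT|\le\sum_j\|\operatorname{Av}_kX_{kj}(s)v_k\|\,\|X_{k'j}(s')v'\|\le\frac CN\cdot C\sqrt N. \tag{4.1}$$
If it lies in $v'$, group the trace as $(v'X_{kj})(vX_{k'j})$ and use the adjoint bounds. The argument also applies when the second occurrence of $k$ is inserted inside a factor $\Omega$.

**Rule 2.** *Suppose $k=k'$, and let $l$ be another index variable. Up to $o(1)$ in $\operatorname{Av}_lT$, a fermion with index $l$ can be moved within $A'$ or $B'$ as if it commuted with $X$ and anticommuted with the fermions carrying other index variables. One may then substitute*
$$\psi_l(t)\psi_l(t')\to G(\mathrm i(t-t')),\qquad\psi_l(t)\Omega\psi_l(t')\to W(t-t')\Omega.$$

Consider a move within $A'$; moves within $B'$ are symmetric. Write $X_{kj}(s)$ as a sum of two monomials. Each exchange produces an error
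$$\sum_j\operatorname{Av}_l\mathbb E\operatorname{Tr}\big(\{\psi_l(t),\psi_m(t'')\}\,v\,X_{kj}(s')\,v'\big),$$
where $m$ is $j$ or an index variable other than $l$. The words may now depend on $j$, but only one of them depends on $l$. Since (2.6) allows $j$-dependent words, the estimate (4.1) applies with the average over $l$. The error is $O(N^{-1/2})$.

We can thus bring both fermions with index $l$ next to the same $\Omega$, without exchanging them with each other. By Proposition 6, the substitution then has error
$$\mathbb E\operatorname{Tr}\Big(Y\,U\sum_jX_{kj}v_j\Big),$$
where $\|Y\|\to0$, $U$ is a unitary independent of $j$, and the $v_j$ are averages of words. This tends to zero by (2.5). The expression left after the substitution has the same form as $T$, so the rule can be repeated.

### 4.2 The equation for $\bar F_N$

By (2.2),
$$\partial_{t_1}\bar F_N=2\sigma\operatorname{Av}_i\sum_{I\ni i}\mathcal B\big(\xi_I\eta_I(t_1),\psi_i(t_2)\big).$$
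Integrate by parts using (2.1), write the two copies of $\eta=\eta_I$ as in (3.3), and recall that $2\sigma^2n_N\to J^2/2$. There are three kinds of terms.

*(a) The derivative falls on a factor $\Omega$.* The products $\eta(t_1)$ and $\psi_i(t_2)$ have no common index variable. All these terms vanish in the limit by Rule 1.

*(b) The derivative falls on $\eta(t_1)$.* For $0\le s\le t_1$, the first argument of $\mathcal B$ becomes
$$\mathrm i[\Gamma_I(s),\eta(t_1)]=-\psi_i(s)\eta(s)\eta(t_1)-\eta(t_1)\eta(s)\psi_i(s).$$
By Rule 1 only $k=k'=i$ survives. Rule 2 gives
$$-2\operatorname{Re}\big(G(\mathrm i(t_1-s))^{q-1}\big)\bar F_N(s,t_2)+o(1).$$

*(c) The derivative falls on $\psi_i(t_2)$.* For $0\le s\le t_2$, the second argument becomes
$$\mathrm i[\Gamma_I(s),\psi_i(t_2)]=\eta(s)\psi_i(s)\psi_i(t_2)+\psi_i(t_2)\psi_i(s)\eta(s).$$
The surviving terms have $k=k'=k_r$ for some $1\le r\le q-1$. Their sign is $(-1)^{r-1}(-1)^{q-1-r}=1$. The pair with index $i$ contributes $2G_R(t_2-s)$ in total. The other $q-2$ pairs are nested around $\Omega$, and each contributes $W(t_1-s)$. The result is
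$$2(q-1)G_R(t_2-s)W(t_1-s)^{q-2}\bar F_N(t_1,s)+o(1).$$

Altogether,
$$\partial_{t_1}\bar F_N(t_1,t_2)=-\int_0^{t_1}\Sigma_R(t_1-s)\bar F_N(s,t_2)\,ds+\int_0^{t_2}G_R(t_2-s)V(t_1-s)\bar F_N(t_1,s)\,ds+o(1).$$
The error tends to zero pointwise and is locally bounded uniformly in $N$. Also $\bar F_N(0,t_2)\to G_R(t_2)$, since $X_{ij}(0)=\delta_{ij}$.

By (3.4), the solution $F$ of (1.3) satisfies the same equation and initial condition without errors. So the locally bounded function $d=\limsup_N|\bar F_N-F|$ obeys
$$d(t_1,t_2)\le C\int_0^{t_1}\Big(\int_0^td(s,t_2)\,ds+\int_0^{t_2}d(t,s)\,ds\Big)dt.$$
Gronwall's inequality gives $d=0$. Hence $\bar F_N\to F$.

### 4.3 Removing the disorder average

For every density matrix $D$,
$$\sum_{|I|=q}(\operatorname{Tr}D\Gamma_I)^2\le\sqrt e\,N^{q/2}. \tag{4.2}$$
Bounds of this order, and their use for self-averaging, appear in [ACKK]. Here is a short proof. The matrices $\psi_i\otimes\psi_i$ are commuting Hermitian involutions, so $\prod_i(1+\mathrm iN^{-1/2}\psi_i\otimes\psi_i)$ has norm at most $\sqrt e$. The real part of its expectation in $D\otimes D$ is $\sum_{|I|\text{ even}}N^{-|I|/2}(\operatorname{Tr}D\Gamma_I)^2$, where $\Gamma_I=\mathrm i^{|I|/2}\prod_{i\in I}\psi_i$. All terms are nonnegative, so (4.2) follows.

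Splitting a general matrix $Y$ into four positive parts gives $\sum_{|I|=q}|\operatorname{Tr}\Gamma_IY|^2\le CN^{q/2}\|Y\|_1^2$, where $\|\cdot\|_1$ is the trace norm.

Write $F_N=f/f_0$, where
$$f_0=\operatorname{Tr}\Omega^2,\qquad f=\sum_j\operatorname{Tr}\big(\Omega X_{1j}(t_1)\Omega X_{1j}(t_2)\big).$$
By (2.1), $\partial_If=\sigma\operatorname{Tr}(\Gamma_IY)$ for a random matrix $Y$ that does not depend on $I$. We claim that $\mathbb E\|Y\|_1\le C$. The matrix $Y$ is an integral, over a bounded range, of terms of two types.

- Differentiating $\Omega$ gives $\sum_jO_j(t_1)O_j(t_2)$, where $O_j(t)=Z^{-1/2}e^{-sH}X_{1j}(t)e^{-(\beta/2-s)H}$. The weighted arithmetic–geometric mean inequality in an eigenbasis of $H$ gives $\|O_j(t)\|\le\|X_{1j}(t)\Omega\|$. Now use (2.6).
- Differentiating a real-time propagator gives $\sum_jv\,X_{1j}\,v'$, where only one of the words $v,v'$ depends on $j$. Now use (2.5) or its adjoint.

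This proves the claim. The Gaussian $L^1$ Poincaré inequality $\mathbb E|f-\mathbb Ef|\le2\,\mathbb E|\nabla f|$ (see [P]) gives
$$\mathbb E|f-\bar F_N|\le C\sigma N^{q/4}=O(N^{(2-q)/4}).$$
In the same way, $\mathbb E|f_0-1|\to0$. Therefore $F_N\to F$ in probability. ∎

## 5. Proof of Theorem 2

Let $\nu=(q-1)J^2m_G^{*(q-2)}$, so that $V(t)=\int e^{\mathrm itx}\nu(dx)$ and $\nu*m_G=(q-1)m_\Sigma$. For $a>0$ set
$$r(\omega)=|R_G(a+\mathrm i\omega)|,\qquad T_au=r\cdot\big(\nu*(ru)\big),\qquad k(a)=\|T_a\|_{L^2\to L^2}.$$
The function $r$ is positive, even and real analytic. By (1.1) and (3.4), $|R_G(z)|\le C/(1+|z|)$ on each half-plane $\operatorname{Re}z\ge a_0>0$.

Let $P_a(y)=a/(a^2+y^2)$, $p=P_a*\rho_G$ and $\tilde p=P_a*\rho_\Sigma$. Since $p=\operatorname{Re}R_G(a+\mathrm i\,\cdot)$, taking real parts in (3.4) gives
$$p/r^2=a+\tilde p. \tag{5.1}$$

**Step 1: $W$ vanishes at infinity.** From $p\le r$ and (5.1) we get $p\tilde p\le1$. Hence $\int p\tilde p\le\int\sqrt{p\tilde p}\le\pi J$. By Plancherel's theorem and $m_f\le\rho_f$,
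$$I_a:=\int(P_a*m_G)(P_a*m_\Sigma)\,d\omega=\frac{\pi J^2}2\int e^{-2a|t|}W(t)^q\,dt\le\pi J.$$
So $W\in L^q$, and $I_a$ has a finite positive limit as $a\downarrow0$. Since $W$ is uniformly continuous, it vanishes at infinity. In particular, $m_G$ and $\rho_G$ have no atoms.

**Step 2: $k(a)>1$ for small $a$.** Let $\chi(\omega)=1/\cosh(\beta\omega/2)$. Testing $T_a$ on $\chi p/r$ and using (5.1),
$$k(a)\ge\frac{\int(\chi p)\,\big(\nu*(\chi p)\big)}{\pi a+\int(\chi p)(\chi\tilde p)}. \tag{5.2}$$
Put $E_a(y)=\min(1,\beta|y|)P_a(y)$. For $f=G,\Sigma$,
$$|\chi\cdot(P_a*\rho_f)-P_a*m_f|\le E_a*\rho_f.$$
Replace $\chi p$ by $P_a*m_G$ and $\chi\tilde p$ by $P_a*m_\Sigma$ in the integrals in (5.2). The errors are bounded by multiples of
$$\iint(P_a*E_a)(x-x')\,\rho_G(dx)\,\mu(dx'),\qquad\mu\in\{\rho_\Sigma,\ \nu*\rho_G\}.$$
We have $P_a*E_a\le\min(\pi\beta/2,\pi P_{2a})$, and $\rho_G$ has no atoms. So these errors tend to zero as $a\downarrow0$, by dominated convergence.

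The numerator of (5.2) is therefore $(q-1)I_a+o(1)$, and the denominator is $I_a+o(1)$. Hence $\liminf_{a\downarrow0}k(a)\ge q-1$.

**Step 3: an analytic family of operators.** For $\operatorname{Re}z>0$ let
$$h_z(\omega)=R_G(z+\mathrm i\omega)R_G(z-\mathrm i\omega),\qquad A_z=\sqrt V\,h_z(D)\sqrt V\quad\text{on }L^2(\mathbb R),$$
where $h(D)$ is the Fourier multiplier with symbol $h$. On $\operatorname{Re}z\ge a_0>0$,
$$\|h_z\|_\infty+\|h_z\|_2\le C/(1+|z|), \tag{5.3}$$
because one of $|z\pm\mathrm i\omega|$ is at least $|z|$. The family $A_z$ is analytic. Each $A_z$ is compact, since $V$ and $h_z$ vanish at infinity.

For real $a$, $A_a=SS^*$ with $S=\sqrt V\,r(D)$, and $S^*S$ is the Fourier conjugate of $T_a$. Thus $A_a\ge0$, $T_a$ is compact, and $\|A_a\|=k(a)>0$.

We claim that
$$\|A_{a+\mathrm iy}\|<k(a)\qquad(y\ne0). \tag{5.4}$$
Factoring out the phase of $h_{a+\mathrm iy}$ gives $\|A_{a+\mathrm iy}\|\le\|\sqrt V\,|h_{a+\mathrm iy}|(D)\sqrt V\|$. Moreover,
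$$|h_{a+\mathrm iy}(\omega)|=r(\omega+y)r(\omega-y)<\tfrac12\big(r(\omega+y)^2+r(\omega-y)^2\big)$$
for almost every $\omega$, because $r$ is analytic and not periodic. Each operator $\sqrt V\,r(D\pm y)^2\sqrt V$ is unitarily equivalent to $A_a$. Evaluating on a top eigenvector of $\sqrt V\,|h_{a+\mathrm iy}|(D)\sqrt V$ proves (5.4).

By (5.4) and the three-lines theorem, $\log k$ is convex. By (5.3), it tends to $-\infty$ as $a\to\infty$. So $k$ is continuous and strictly decreasing, with strictly negative right derivative. By Step 2, there is a unique $a_*>0$ with
$$k(a_*)=1. \tag{5.5}$$

**Step 4: Laplace inversion.** Extend $F$ and $G_R$ by zero to negative times, and put
$$f_z(x)=\int e^{-2zt}F(t+x/2,t-x/2)\,dt.$$
Define $e_z$ in the same way from $G_R(t_1)G_R(t_2)$. Then $e_z$ is even and has Fourier transform $h_z$. For large $\operatorname{Re}z$, equation (1.3) becomes $f_z=e_z+e_z*(Vf_z)$. Put $b_z=\sqrt V e_z$ and evaluate at $x=0$:
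$$\Phi(z):=\int_0^\infty e^{-2zt}\big(F(t,t)-G_R(t)^2\big)\,dt=\int b_z\cdot(1-A_z)^{-1}b_z\,dx.$$

By the analytic Fredholm theorem, the right side is meromorphic on $\operatorname{Re}z>0$. By (5.3), it is $O(|z|^{-2})$ at infinity in $\operatorname{Re}z\ge a_*/2$. By (5.4), its only possible pole in $\operatorname{Re}z\ge a_*$ is $a_*$. That pole is at most simple, because
$$\|(1-A_a)^{-1}\|=(1-k(a))^{-1}\le C/(a-a_*)\qquad(a\downarrow a_*).$$

It remains to see that the pole is present. The operator $T_{a_*}$ preserves positivity, so it has a nonzero fixed vector $u\ge0$. Let $\check u$ be the inverse Fourier transform of $u$, and put $v=S\check u$. Then $A_{a_*}v=v$ and $\langle b_{a_*},v\rangle=(2\pi)^{-1}\int ru>0$. For real $a>a_*$ the function $b_a$ is real, and Cauchy–Schwarz gives
$$\Phi(a)\ge\frac{|\langle b_a,v\rangle|^2}{\langle v,(1-A_a)v\rangle}\to+\infty\qquad(a\downarrow a_*).$$
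So $\Phi$ has a simple pole at $a_*$ with positive residue. Shift the inversion contour slightly to the left of $a_*$ and use $|G_R|\le1$. This proves Theorem 2 with $\lambda=2a_*$. ∎

## 6. Proof of Theorem 3

By rescaling time we may take $\beta=\pi$, so that $\omega_j=2j+1$. Set
$$\varepsilon=J^{-2\Delta},\qquad g=G/\varepsilon,\qquad s=g^{q-1},\qquad c(\tau)=b\sin^{-2\Delta}\tau,\qquad s_c=c^{q-1}.$$
We use the sine coefficients in (1.1) also for $c$ and $s_c$. The classical beta integral gives
$$(\sin^{-2p})^\wedge_j=C_p\,\frac{\Gamma(p+\omega_j/2)}{\Gamma(1-p+\omega_j/2)},\qquad C_p=\frac{4^{p-1}\pi}{\Gamma(2p)\sin\pi p}\qquad(0<p<1). \tag{6.1}$$
The definition of $b$ says that $b^qC_\Delta C_{1-\Delta}=1$. Together with (1.2), this gives
$$1/\hat g_j=\varepsilon\omega_j+\hat s_j,\qquad1/\hat c_j=\hat s_{c,j}. \tag{6.2}$$

The monotonicity argument used for uniqueness diverges for the pair $g,c$. We repair it with the weight $w(\tau)=\sin^\alpha\tau$, where $\alpha=1+2\Delta$, and prove
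$$\mathcal D:=\int_0^\pi w\,(g-c)(s-s_c)\,d\tau\le b\,\varepsilon. \tag{6.3}$$
Theorem 3 follows from (6.3), because $(g-c)(s-s_c)\ge c^q(g/c-1)^2$.

**Step 1: multiplication by $w$.** Since $1<\alpha<2$,
$$w(\tau)=2\sum_{n\ge1}w_n(1-\cos2n\tau),\qquad w_n=\frac{\Gamma(\alpha+1)\sin(\pi\alpha/2)}{2^\alpha\pi}\,\frac{\Gamma(n-\alpha/2)}{\Gamma(n+1+\alpha/2)}.$$
The $w_n$ are positive, decreasing and $O(n^{-1-\alpha})$.

Suppose $f\sin\tau$ is integrable, and regard $\hat f$ as an odd function of the odd integer $\omega$. Dominated convergence gives
$$(wf)^\wedge(\omega)=\sum_{n\ge1}w_n\big(2\hat f(\omega)-\hat f(\omega+2n)-\hat f(\omega-2n)\big).$$
The series converges absolutely because $\hat f(\omega)=O(|\omega|)$. Its right side vanishes when $\hat f(\omega)$ is replaced by $\omega$. We can therefore rewrite it as
$$\omega_j(wf)^\wedge_j=\sum_{k\ne j}L_{jk}\Big(\frac{\hat f_j}{\omega_j}-\frac{\hat f_k}{\omega_k}\Big),\qquad L_{jk}=\omega_j\omega_k\big(w_{|j-k|}-w_{j+k+1}\big)>0, \tag{6.4}$$
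with $j,k\ge0$. Define
$$\mathcal E(x,y)=\sum_{j<k}L_{jk}(x_j-x_k)(y_j-y_k).$$

Let $\gamma_j=\hat c_j/\omega_j$ and $\kappa=\pi b/4$. By (6.1), $\hat c_j$ decreases, and so does $\gamma_j$. The weight was chosen so that $wc=b\sin\tau$, which gives $(wc)^\wedge_j=\kappa\delta_{j0}$. Summing (6.4) for $f=c$ over $j\le n$ yields
$$\sum_{j\le n<k}L_{jk}(\gamma_j-\gamma_k)=\kappa\qquad(n\ge0).$$
All terms are positive. Writing $x_j-x_k=\sum_{j\le n<k}(x_n-x_{n+1})$, we obtain
$$\mathcal E(\gamma,x)=\kappa(x_0-x_\infty) \tag{6.5}$$
for every sequence $x$ of bounded variation, with absolute convergence.

**Step 2: a formula for $\mathcal D$.** Put
$$Y_j=\frac1{\omega_j\hat g_j},\qquad Y^c_j=\frac1{\omega_j\hat c_j},\qquad x=Y-Y^c,\qquad h=\frac xY=1-\frac{\hat g}{\hat c}.$$
Since $1/Y_j=\int\omega_j^2(\omega_j^2+u^2)^{-1}\rho_g(du)$, the sequence $Y_j$ decreases to $\varepsilon$ and $\omega_j^2Y_j$ increases. By (6.1), $Y_j^c$ decreases to $0$. So $x$ and $Yh^2=x^2/Y$ have bounded variation, and both tend to $\varepsilon$. By (6.2),
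$$(\hat s_j-\hat s_{c,j})/\omega_j=x_j-\varepsilon.$$

The function $g$ is symmetric about $\pi/2$ and has bounded variation. Its sine series $\frac4\pi\sum_j\hat g_j\sin\omega_j\tau$ therefore converges boundedly on $(0,\pi)$. Since $w(s-s_c)$ is integrable, (6.4) gives
$$\frac\pi8\int_0^\pi wg(s-s_c)=\sum_j\frac{\hat g_j}{\omega_j}\sum_{k\ne j}L_{jk}(x_j-x_k)=\mathcal E(\hat g/\omega,x).$$
The rearrangement is allowed because the double series converges absolutely. Indeed, $x$ has bounded variation, $\hat g_j\le1/(\varepsilon\omega_j)$, and
$$\sup_n\sum_{j\le n<k}w_{k-j}\frac{\omega_k}{\omega_j}\le\sum_{d\ge1}w_d\big(d+2d(1+\log d)\big)<\infty.$$

By $wc=b\sin\tau$ and (6.5),
$$\frac\pi8\int_0^\pi wc(s-s_c)=\kappa(x_0-\varepsilon)=\mathcal E(\gamma,x).$$
Subtracting the two identities gives
$$\frac\pi8\mathcal D=-\mathcal E(\gamma h,Yh). \tag{6.6}$$

**Step 3: a termwise inequality.** For $j<k$,
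$$(\gamma_jh_j-\gamma_kh_k)(Y_jh_j-Y_kh_k)-\tfrac12(\gamma_j-\gamma_k)(Y_jh_j^2-Y_kh_k^2)$$
$$=\tfrac12(\gamma_j+\gamma_k)(Y_jh_j^2+Y_kh_k^2)-(\gamma_jY_k+\gamma_kY_j)h_jh_k.$$
Put $\vartheta=\sqrt{Y_j/Y_k}$. The right side is nonnegative provided $\gamma_j/\vartheta+\gamma_k\vartheta\le\gamma_j+\gamma_k$. This holds for $1\le\vartheta\le\gamma_j/\gamma_k$, and the monotonicity properties above give
$$1\le\vartheta\le\omega_k/\omega_j\le\gamma_j/\gamma_k.$$

Summing and using (6.5),
$$\mathcal E(\gamma h,Yh)\ge\tfrac12\mathcal E(\gamma,Yh^2)=\tfrac\kappa2(Y_0h_0^2-\varepsilon)\ge-\tfrac\kappa2\varepsilon.$$
With (6.6), this proves (6.3). ∎

## 7. Proof of Theorem 4

We keep $\beta=\pi$ and let $\varepsilon\to0$. We must show that $a_*\to1$. By (5.5) and the monotonicity of $k$, it suffices to prove the following for small $\varepsilon$: $k(a)>1$ for each fixed $0<a<1$, and $k(a)<1$ for each fixed $a>1$.

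Since $J^2\varepsilon^q=1$, the operator $T_a$ is unchanged if we redefine
$$r(\omega)=|R_g(a+\mathrm i\omega)|,\qquad\nu=(q-1)m_g^{*(q-2)}.$$
We do so from now on. Then (5.1) implies
$$r^2\le\frac{P_a*\rho_g}{P_a*\rho_s}. \tag{7.1}$$

**Step 1: convergence of $r$ and $\nu$.** By Theorem 3, $g/c\to1$ in $L^2(0,\pi)$. Hence $\hat g_j\to\hat c_j$ for each $j$. Since $g$ is convex, also $g\to c$ locally uniformly on $(0,\pi)$. Therefore
$$\int e^{xy}m_g(dx)\to b\cos^{-2\Delta}y\qquad(|y|<\pi/2),$$
and $m_g$ converges weakly to the measure $m_c$ with Fourier transform $b\cosh^{-2\Delta}t$. This measure has a density, by the classical formula
$$\int_{\mathbb R}\frac{e^{\mathrm i\omega t}\,dt}{\cosh^{2p}t}=\frac{2^{2p-1}}{\Gamma(2p)}\,|\Gamma(p+\mathrm i\omega/2)|^2\qquad(p>0). \tag{7.2}$$
It follows that $\nu\to\nu_c$ weakly, where
$$\int e^{\mathrm itx}\nu_c(dx)=V_0\cosh^{-\zeta}t,\qquad V_0=(q-1)b^{q-2},\qquad\zeta=2-4\Delta\ge1.$$

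From $R_g(z)=\int z(z^2+x^2)^{-1}\rho_g(dx)$ we get $|R_g(z)|\le C(1+|z|)^3\hat g_0$ on $\operatorname{Re}z\ge a_0>0$, with $C$ depending only on $a_0$. Montel's theorem, (6.1) and (B) give
$$R_g(z)\to R_c(z):=b\,C_\Delta\frac{\Gamma(\Delta+z/2)}{\Gamma(1-\Delta+z/2)}$$
locally uniformly. So $r\to r_c:=|R_c(a+\mathrm i\,\cdot)|$ locally uniformly. The function $r_c$ vanishes at infinity.

**Step 2: the conformal eigenfunction.** This computation is due to [K, MS]. Let
$$\varphi(\omega)=\big|\Gamma\big(\Delta+(a+\mathrm i\omega)/2\big)\big|^2.$$
Apply (7.2) with $p=\Delta+a/2$ and with $p=1-\Delta+a/2$. The result is
$$r_c^2\,(\nu_c*\varphi)=k_c(a)\,\varphi,\qquad k_c(a)=(q-1)\frac{\Gamma(2-2\Delta)\,\Gamma(2\Delta+a)}{\Gamma(2\Delta)\,\Gamma(2-2\Delta+a)}. \tag{7.3}$$
The function $k_c$ is strictly decreasing, and $k_c(1)=1$.

**Step 3: the case $a<1$.** By (7.3), $\varphi/r_c\in L^2$ is an eigenfunction of $u\mapsto r_c\cdot(\nu_c*(r_cu))$ with eigenvalue $k_c(a)>1$. So some continuous, compactly supported function has Rayleigh quotient greater than one for this operator. By Step 1, the same function has Rayleigh quotient greater than one for $T_a$ when $\varepsilon$ is small. Hence $k(a)>1$.

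**Step 4: high frequencies when $a>1$.** An upper bound on $k(a)$ requires control of $r$ outside compact sets. We claim that there are $\theta<1$ and $\Lambda$ such that, for all small $\varepsilon$,
$$r(\omega)^2\,\nu(\mathbb R)\le\theta\qquad(|\omega|\ge\Lambda). \tag{7.4}$$

For $L>0$, split $m_g=m^{\rm lo}+m^{\rm hi}$ and $\rho_g=\rho^{\rm lo}+\rho^{\rm hi}$ according to $|x|\le L$ and $|x|>L$. Let $\nu_L=(q-1)(m^{\rm lo})^{*(q-2)}$. The binomial expansion gives $m_s=m_g^{*(q-1)}\ge\nu_L*m^{\rm hi}$. For $\pm x>L$,
$$\frac{\cosh(\pi(x+u)/2)}{\cosh(\pi x/2)}\ge\frac{e^{\pm\pi u/2}}{1+e^{-\pi L}}.$$
By Cauchy–Schwarz and the evenness of $\nu_L$, for every real $y$,
$$\int e^{\pm\pi u/2}P_a(y-u)\,\nu_L(du)\ge\frac{\big(\int e^{\pi u/4}\nu_L(du)\big)^2}{\int P_a(y-u)^{-1}\nu_L(du)}\ge P_a(y)\,\frac{\big(\int e^{\pi u/4}\nu_L(du)\big)^2}{\int(1+u^2/a^2)\,\nu_L(du)}.$$
Combining these three inequalities,
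$$P_a*\rho_s\ge B_L\,P_a*\rho^{\rm hi},\qquad B_L=\frac{\big(\int e^{\pi u/4}\nu_L(du)\big)^2}{(1+e^{-\pi L})\int(1+u^2/a^2)\,\nu_L(du)}.$$

Since $\int e^{yu}\nu_c(du)=V_0\cos^{-\zeta}y$ for $|y|<\pi/2$,
$$\lim_{L\to\infty}\lim_{\varepsilon\to0}B_L=V_0\,\frac{2^\zeta}{1+\zeta/a^2}>V_0.$$
The strict inequality uses $a>1$ and $2^\zeta\ge1+\zeta$ for $\zeta\ge1$. Fix $L$ and $B>V_0$ such that $B_L\ge B$ for all small $\varepsilon$.

If $L'\ge L$ and $|\omega|\ge2L'$, then $P_a(\omega-x)$ varies by a factor of at most $9$ over $|x|\le L'$. So (7.1) gives
$$r(\omega)^2\le\frac1B+9\,\frac{\rho_g([-L,L])}{\rho_s([-L',L'])}.$$
As $\varepsilon\to0$, the numerator stays bounded and the denominator tends to $\int_{-L'}^{L'}\cosh(\pi x/2)\,m_c^{*(q-1)}(dx)$. This integral diverges as $L'\to\infty$, because $s_c(0+)=\infty$. Since $\nu(\mathbb R)\to V_0<B$, a large $L'$ proves (7.4).

**Step 5: the case $a>1$.** We use the Schur test. If a positive function $\Psi$ satisfies $r^2(\nu*\Psi)\le\theta_2\Psi$, then $k(a)\le\theta_2$.

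Fix $\theta_1,\theta_2$ with $\max(\theta,k_c(a))<\theta_1<\theta_2<1$, and take $\Psi=\varphi+\delta$. By (7.3),
$$r_c^2(\nu_c*\Psi)=k_c(a)\varphi+\delta V_0r_c^2.$$
Outside a compact set, $V_0r_c^2\le\theta_1$. On that compact set, $\varphi$ is bounded below. We can therefore fix $\delta>0$ so that $r_c^2(\nu_c*\Psi)\le\theta_1\Psi$ everywhere.

The function $\varphi$ is bounded and Lipschitz, so $\nu*\varphi\to\nu_c*\varphi$ uniformly. The limit vanishes at infinity. By (7.4), there is $\Lambda'\ge\Lambda$ such that, for $|\omega|\ge\Lambda'$ and small $\varepsilon$,
$$r^2(\nu*\Psi)\le\theta\Big(\delta+\frac{\nu*\varphi}{\nu(\mathbb R)}\Big)\le\theta_2\delta\le\theta_2\Psi.$$
On $[-\Lambda',\Lambda']$, uniform convergence gives $r^2(\nu*\Psi)\le\theta_2\Psi$ for small $\varepsilon$. Hence $k(a)\le\theta_2<1$.

Thus $a_*\to1$, so $\lambda=2a_*\to2$ at $\beta=\pi$. Undoing the rescaling gives $\beta\lambda\to2\pi$. ∎
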